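\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\DeclareMathOperator{\poly}{\mathsf{poly}}
\DeclareMathOperator{\lev}{\mathsf{level}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Dict}{\mathsf{Dict}}
\newcommand{\Search}{\mathsf{Search}}
\newcommand{\Bin}{\mathsf{Bin}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\begin{document}
\title{A Deterministic Dynamic Dictionary\\ with Optimal Worst-Case Time Operations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hash tables support insertions, deletions, and queries in constant time, but they fail with a small probability. Recent work shows that this is unavoidable. A deterministic linear-space dictionary for $n$ keys from a universe of size $n^2$ needs $\Omega(\log\log n)$ time per operation, even amortized. The best known upper bound is $(\log\log n)^{1+o(1)}$.

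We close the gap. We present a deterministic dictionary over a universe of size $u$ that uses linear space and performs every operation in $O(\log\log u)$ time in the worst case. It also answers predecessor queries, so the van Emde Boas bound is attainable in linear space without randomization or amortization. For polynomial universes, the dictionary can be made space-efficient and can store multisets.
\end{abstract}

\section{Introduction}
A \emph{dynamic dictionary} maintains a set of $n$ keys from a universe $[u]$ under insertions, deletions, and membership queries. It is \emph{ordered} if it also finds the predecessor and the successor of any $x\in[u]$. It uses \emph{linear space} if it occupies $O(n)$ words, and it is \emph{space-efficient} if it occupies $(1+o(1))\cdot n\log(u/n)+O(n)$ bits.\footnote{Logarithms are binary.}

With randomization, space efficiency is compatible with constant time per operation. Arbitman, Naor, and Segev~\cite{ANS} proved this for dictionaries, and Bercea and Even~\cite{BE} proved it for filters with deletions. Both guarantees hold only as long as the data structure does not overflow, an event that is unlikely during a polynomial number of operations. This paper determines how fast a dictionary can be if it is never allowed to fail.

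\head{The Deterministic Setting.}
Whether a deterministic linear-space dictionary can run in constant time is the first question on Thorup's list of open problems in memory of P\u{a}tra\c{s}cu~\cite{Thorup}. Yingchareonthawornchai and Zuzic~\cite{YZ} recently answered it negatively, with a lower bound of $\Omega(\log\log\log n)$ for $u=n^2$. A subsequent paper~\cite{NT} raises the lower bound to $\Omega(\log\log n)$ and gives an upper bound of $(\log\log n)^{1+o(1)}$ for polynomial universes.

The time $O(\log\log u)$ is also a long-standing target for ordered dictionaries. The van Emde Boas tree~\cite{vEB} achieves it deterministically, but its space grows with $u$. Willard's y-fast trie~\cite{Willard} achieves it in linear space, but relies on a dynamic hash table. The deterministic linear-space structure of Andersson and Thorup~\cite{AT} takes time $O(\log\log n\cdot\log\log u/\log\log\log u)$.

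\subsection{Our Contributions}
We obtain the van Emde Boas bound deterministically, in linear space, and in the worst case.

\begin{theorem}\label{thm:main}
For every $u$, there is a deterministic ordered dictionary over $[u]$ with the following guarantees: (1)~Every insertion, deletion, membership query, predecessor query, and successor query takes $O(\log\log u)$ time in the worst case. (2)~The space is $O(n+1)$ words, where $n$ is the current number of keys. (3)~Every key may carry one word of satellite data.
\end{theorem}

Together with the lower bound of~\cite[Section~B]{NT}, this settles the complexity of the problem.

\begin{corollary}\label{cor:tight}
The optimal time per operation of a deterministic linear-space dictionary over $[n^2]$ is $\Theta(\log\log n)$. This holds for worst-case and for amortized time, in the RAM model and in the cell-probe model.
\end{corollary}

Space efficiency costs no additional time.

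\begin{theorem}\label{thm:succinct}
Let $n\le u\le\poly(n)$, and let words have $\Theta(\log n)$ bits. There is a deterministic dictionary for multisets of cardinality at most $n$ over $[u]$ that occupies $(1+o(1))\cdot n\log(u/n)+O(n)$ bits. After $o(n)$ initialization time, every operation takes $O(\log\log n)$ time in the worst case.
\end{theorem}

A y-fast trie finds the longest stored prefix of the query by a binary search that makes $\log\log u$ dictionary lookups. Without randomization, we can afford only a constant number of full lookups. We overcome this in three steps.
\begin{enumerate}
\item For small sets with plenty of space, we search for the length of the prefix and for its age simultaneously. The costs of the two searches add instead of multiplying.
\item In polynomial space, we divide the trie into $O(\log\log\log n)$ levels, each made of such small sets. A separate search in every level would be too slow. Instead, we compute the bits of the answer in the current level and check from time to time that they are also correct for the deeper levels. The checks are recursive, and together they use only a small constant fraction of the time.
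\item In near-linear space, we keep $O(\log\log u)$ static summaries of the trie. Few nodes with many keys below them are missing from all the summaries, so each such node can afford polynomial space.
\end{enumerate}

\subsection{Our Model}
\head{Memory Access Model.}
We use the word RAM with words of at least $\log u$ bits and the standard instructions, including multiplication and division. The algorithms are uniform and need no precomputed constants. The hidden constants are large, and we do not optimize them.

\head{Worst Case vs.\ Amortized.}
All our time bounds hold for every single operation. The sequence of operations may be arbitrarily long and may depend on the contents of the memory.

\subsection{Related Work}
\head{Dictionaries.}
Static dictionaries with constant query time and linear space~\cite{FKS} can be built deterministically in $O(n\log n)$ time~\cite{HMP}. Before~\cite{YZ,NT}, lower bounds for the deterministic dynamic problem were known for restricted classes of algorithms~\cite{DKM,MNR,Sundar}. Constant amortized time is possible for very short and for very long keys~\cite{YZ}, so Theorem~\ref{thm:main} is not optimal for every pair $(n,u)$. For predecessor queries with $u=n^2$, it is optimal even among static linear-space structures~\cite{PT}.

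\head{Techniques.}
We use the logarithmic method~\cite{BS}, its deamortization and global rebuilding~\cite{OvL}, and the rule of always serving the largest pile~\cite{DS,LO}. The reduction in Sec.~\ref{sec:reduce} follows the y-fast trie. Layering a search structure by rapidly decreasing weights is the idea behind exponential search trees~\cite{AT}. Our residue trie is a variant of the idea of Pagh~\cite{Pagh} of concatenating signatures that are recomputed at different rates. Lemma~\ref{lem:max}(a) is a form of the maximum-finding bounds of Gao et al.~\cite{Gao}, and binary search with backtracking appears in~\cite{FRPU}. From~\cite{NT} we use only the lower bound, and only in Corollary~\ref{cor:tight}.

\subsection{Paper Organization}
Sec.~\ref{sec:prelim} collects definitions and tools. Sec.~\ref{sec:reduce} reduces Theorem~\ref{thm:main} to a prefix search problem with slow insertions and no deletions. We solve this problem in polynomial space in Sec.~\ref{sec:poly}, and in near-linear space in Sec.~\ref{sec:linear}. Sec.~\ref{sec:proof} completes the proofs of both theorems.

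\section{Preliminaries}\label{sec:prelim}
\head{Notation.}
Let $[k]\triangleq\{0,\ldots,k-1\}$ and $w\triangleq\lceil\log u\rceil$. We assume that $w$ exceeds a sufficiently large constant. Arithmetic on $O(w)$-bit integers takes constant time.

Fix a power of two $\sigma$ with $w^{c_0}\le\sigma<2w^{c_0}$, where $c_0$ is a sufficiently large constant. The factors written as $\poly(w)$ in Secs.~\ref{sec:prelim} and~\ref{sec:poly} do not depend on $c_0$, so we may assume that they are at most $\sigma/2$.

\subsection{Prefix Search Definitions}
All strings have length at most $3w$. A prefix of a string is called a \emph{node}. Every node has a \emph{name} in $[2^{3w}]$, and distinct nodes have distinct names. A string is passed to an operation as a subroutine that, given $\ell$, returns in constant time the $\ell$th symbol and the name of the prefix of length $\ell$. A key is a binary string of length $w$, and the name of a prefix of a key is a $1$ followed by the bits of the prefix.

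The trie $\TT(X)$ of a sequence $X$ of strings consists of the root and all prefixes of strings in $X$. The \emph{weight} of a node is the number of strings of $X$ that pass through it. Every node of a stored trie has a \emph{record} that contains its name, its parent, and an array of its children. Let $\ell_X(x)$ denote the length of the longest prefix of $x$ in $\TT(X)$.

\begin{definition}
A \emph{prefix search structure} of capacity $N$ maintains a sequence $X$ of at most $N$ strings under insertions. A \emph{search} for $x$ returns the record of the prefix of $x$ of length $\ell_X(x)$.
\end{definition}

\subsection{Tools}
\head{Memory.}
An array can be initialized or cleared in constant time, at the price of a constant factor in space and access time~\cite[Exercise~2.12]{AHU}. Every structure of fixed capacity occupies a fixed block of memory, with fixed sub-blocks for its components.

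\head{Background Updates.}
An update can be executed in slices, so that queries see the old state until the update is \emph{committed}. To this end, each cell stores an old value, a new value, and the serial number of the last update that wrote to it. A query reads the old value if that update is uncommitted. This costs a constant factor in time and space.

\head{Static Dictionaries.}
We separate names by their residues.

\begin{lemma}\label{lem:mod}
Given $k\ge1$ distinct names, one can find in time $k\poly(w)$ an integer $M\le k^6w^3$ such that the names are distinct modulo $M$.
\end{lemma}
\begin{proof}
The first $3w^2$ primes are at most $w^3$, and at most $3w$ of them divide the difference of two given names. Hence, for every collection of pairs of names, one of these primes separates all but a $1/w$ fraction of the pairs. Repeatedly choose such a prime for the pairs not yet separated. It is found by trying every prime and counting the remaining pairs by sorting. No pair remains after at most $2\log_wk+1$ rounds. Let $M$ be the product of the chosen primes.
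\end{proof}

Hagerup, Miltersen, and Pagh~\cite{HMP} construct a static dictionary with satellite data for $k$ keys from a universe of size $k^{O(1)}$. It has $O(k)$ words and constant query time, and is built deterministically in $O(k\log k)$ time. By Lemma~\ref{lem:mod} and padding, any $k$ names can therefore be stored in a static dictionary of $O(k+w)$ words in time $k\poly(w)$.

\head{Sampling.}
The following fact is due to~\cite{DS,LO}.

\begin{lemma}\label{lem:zero}
Consider $2^{O(w)}$ nonnegative counters, initially zero, and $2^{O(w)}$ rounds. In each round the counters increase by at most $a$ in total and may decrease arbitrarily, after which a largest counter is set to zero. Then all counters are always $O(aw)$.
\end{lemma}
\begin{proof}
Consider the potential $\sum_i\exp(z_i/a)$, where the $z_i$ are the counters. Let $z$ be the largest counter just before it is set to zero. By convexity, the round has increased the potential by at most $\exp(z/a)$. Setting $z$ to zero decreases it by $\exp(z/a)-1$. Thus the potential is $2^{O(w)}$ at the end of every round.
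\end{proof}

A \emph{sampler with period $\Delta$} observes a stream of at most $2^w$ strings whose trie is stored. After every $\Delta$ arrivals, it takes a heaviest non-root node that lies on no previously selected string, if there is one, and \emph{selects} an arrived string through this node. The selected string is \emph{released} $\Delta$ arrivals later. With a priority queue, the sampler takes $\poly(w)$ time per arrival.

\begin{observation}\label{obs:sample}
A non-root node that lies on no released string has weight at most $\Delta w^3$ in the stream.
\end{observation}
\begin{proof}
Let the counter of a node be zero if it lies on a selected string, and its weight otherwise. Lemma~\ref{lem:zero} applies with $a=3w\Delta$. Between selection and release, a weight grows by at most $\Delta$.
\end{proof}

\head{Epochs.}
Fix integers $B\ge2$ and $\lambda\ge1$, and consider a stream of at most $B^\lambda$ strings. After $t$ arrivals, define $s_0\triangleq0$ and, for $1\le i\le\lambda$,
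\[
m_i\triangleq B^{\lambda-i},\qquad T_i\triangleq m_i\lfloor t/m_i\rfloor,\qquad s_i\triangleq\max\{0,\,T_i-m_i+1\}.
\]
\emph{Epoch} $i$ consists of the strings with indices in $(s_{i-1},s_i]$, and $(i,T_i)$ is its \emph{current version}. For $i>1$, the \emph{parent} of a version $(i,T)$ is $(i-1,m_{i-1}\lfloor T/m_{i-1}\rfloor)$. A version determines the strings of its epoch, and it is empty if $T=0$. Every version $(i,T)$ with $T>0$ has a \emph{job} that preprocesses its strings. The job is spread evenly over arrivals $T-m_i+1,\ldots,T-\lfloor m_i/2\rfloor$.

\begin{observation}\label{obs:epoch}
(1)~The epochs partition the strings that have arrived, and fewer than $2m_i$ strings lie in the epochs after epoch $i$. (2)~When a job starts, its strings have arrived and the jobs of its ancestors have finished. The job has finished by the time its version is current. (3)~If a job takes time $\tau$ per string, then every epoch contributes $O(B\tau)$ time to each arrival.
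\end{observation}
\begin{proof}
We have $s_0\le\cdots\le s_\lambda=t$ and $t-s_i\le2m_i-2$. The job of the parent of $(i,T)$ ends by arrival $T-\lfloor m_{i-1}/2\rfloor\le T-m_i$. A job handles at most $2Bm_i$ strings during at least $m_i/2$ arrivals, and the jobs of one epoch do not overlap.
\end{proof}

\head{Finding a Maximum.}
The next lemma lets several binary searches share their cost.

\begin{lemma}\label{lem:max}
Let $z_1,\ldots,z_\lambda\in\{0,\ldots,R\}$ be unknown, and let $z\triangleq\max_iz_i$.
\begin{enumerate}
\item[(a)] Suppose a test $(i,r)$ tells whether $z_i\ge r$. Then $O(\lambda+\log R)$ tests determine $z$.
\item[(b)] Suppose a test $(i,r)$ returns an arbitrary true statement among the following three: ``$z\ge r$'', ``$z_j<r$ for all $j\le i$'', and ``$z_j<r$ for all $j\ge i$''. Then $O(1+\log\lambda+\log R)$ tests determine $z$.
\end{enumerate}
In both cases, if $z>0$, then some test with $r=z$ is answered positively.
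\end{lemma}
\begin{proof}
Consider the points $(i,r)$ with column $1\le i\le\lambda$ and row $1\le r\le R$. A positive answer in row $r$ kills all points in rows at most $r$. An answer stating that $z_j<r$ kills the points of column $j$ in rows at least $r$. Once all points are dead, $z$ is the highest row with a positive answer, or zero if there is none.

For (b), test the median row $r$ of the live points and the median column $i$ of the live points in rows at least $r$. Every answer kills at least a quarter of the live points.

For (a), give a row with $k$ live points the mass $2^k-1$. Test the median row $r$ with respect to mass, in a column that contains a highest live point. This column has a live point in every row of positive mass. A positive answer removes at least half of the mass. A negative answer at least halves the mass of every row from $r$ upward, so it removes at least a quarter of the mass. The initial mass is less than $2^\lambda R$.
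\end{proof}

We apply Lemma~\ref{lem:max} with $R\le3w$, with $\lambda=O(\log w)$ in (a), and with $\lambda=O(w)$ in (b). The strategies are then decision trees of depth $O(\log w)$. We compute all of them once, in $\poly(w)$ time, after which choosing the next test takes constant time.

\section{Reduction: Dictionaries Based on Prefix Search}\label{sec:reduce}
\begin{lemma}\label{lem:reduce}
Suppose that for every $N\le2^w$ there is a prefix search structure for $N$ keys with $N\poly(w)$ words, initialization and insertion time $\poly(w)$, and search time $O(\log w)$. Then Theorem~\ref{thm:main} holds.
\end{lemma}
\begin{proof}
\emph{Deletions and predecessors.}
Deleted keys stay in the trie and are marked as dead. The live keys form a sorted doubly linked list. Each record also stores an array of its ancestors, and the smallest and largest live keys below it. An update takes $\poly(w)$ time.

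Given $x$, perform a search, and then find by binary search the lowest ancestor $v$ of the result (possibly the result itself) that has a live key below it. Either $v=x$, or $x$ is smaller than all live keys below $v$, or it is larger than all of them. In each case the list gives the neighbors of $x$. Call the resulting structure the \emph{index}.

\emph{Buckets.}
We next support $n_0=O(u)$ updates, starting from the empty set, in $O(n_0)$ words. Let $\Delta=\poly(w)$ exceed the initialization time of the index, its update time, and its space per key. Let $s\triangleq\Delta w^2$. If $n_0\le\Delta$, use a single balanced search tree. Otherwise, partition $[u]$ into intervals called buckets, and keep their left endpoints in the index. The keys of each bucket are stored in a balanced tree that supports select, split, and join in logarithmic time. Initially there is one bucket, and the index is initialized during the first $\Delta$ updates.

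Every bucket counts its updates. After every $\Delta$ updates, take a bucket with the largest counter, set this counter to zero, and take also a neighboring bucket if there is one. Suppose they contain $z$ keys. Choose endpoints that divide these keys evenly into $\max\{1,\lfloor z/(2s)\rfloor\}$ new buckets. Update the index in the background during the next $\Delta$ updates. Then commit, join and split the trees accordingly, and give the new buckets zero counters.

By Lemma~\ref{lem:zero}, the size of a bucket differs from its planned size by $O(\Delta w)\le s$. By induction, planned sizes lie in $[2s,4s]$ and actual sizes lie in $[s,5s]$, except that a sole bucket may be smaller. Hence each round makes $O(1)$ index updates, and an index of capacity $O(n_0/\Delta)$ suffices.

Every tree operation takes $O(\log w)$ time. So does maintaining the largest counter, using a balanced tree of the $\poly(w)$ distinct counter values with a list of buckets for each value. A query inspects its bucket and, if necessary, an adjacent one.

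\emph{Unbounded sequences.}
Use global rebuilding~\cite{OvL}. With every update, copy the next four keys, in increasing order, into a fresh instance. Apply the update to the fresh instance as well if the copying has passed its key. When the copying ends, switch to the fresh instance and start again. A copy that starts with $n$ keys ends within $n/3+O(1)$ updates. Thus every instance receives $O(n+1)$ updates, and the size of the set stays within a constant factor of $n$, up to an additive constant, while the instance exists.
\end{proof}

\section{Prefix Search (Polynomial Space)}\label{sec:poly}
In this section, we prove the following lemma.

\begin{lemma}\label{lem:poly}
There is an integer constant $c$ such that the following holds. For every integer $e\ge1$ with $K\triangleq\sigma^{2^e}\le2^w$, there is a prefix search structure for $K$ keys with $K^c$ words, initialization and insertion time at most $\sigma^2$, and search time $O(\log w)$.
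\end{lemma}

\paragraph*{Parametrization.}
Let $\kappa\triangleq\log K$ and $P\triangleq\lceil\log e\rceil$, so that $2^P=O(\log w)$. For $0\le j\le P$, let
\[
e_j\triangleq\lceil e/2^{P-j}\rceil,\qquad \lambda_j\triangleq2^{e_j},\qquad B_j\triangleq K^{1/\lambda_j}.
\]
Let also $\lambda_{-1}\triangleq1$ and $B_{-1}\triangleq K$. All these numbers are integers, and
\begin{equation}\label{eq:par}
\log\lambda_j\le2^j,\qquad \lambda_{j-1}\le\lambda_j\le2\lambda_{j-1}^2,\qquad B_j\ge B_P=\sigma .
\end{equation}

We construct two data structures by induction on $p\le P$.
\begin{itemize}
\item $\Search_p$ is a prefix search structure for $K$ strings of length at most $L\le3w$ over the alphabet $[K^9]$. An insertion takes time at most $B_p^2$.
\item $\Dict_p$ maintains a sequence $X$ of at most $K/B_p^2$ strings. A \emph{lookup} receives a name and returns the record of the node of $\TT(X)$ with this name, if there is one. An insertion takes time at most $B_p^4$.
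\end{itemize}
The structure $\Dict_p$ uses one instance of $\Search_p$, and $\Search_p$ uses instances of $\Dict_j$ with $j<p$. Query times are analyzed in Sec.~\ref{sec:time}.

\subsection{The Residue Trie}
Consider a stream of at most $k=B^\lambda$ strings, where $k\ge\sigma$ and $k^\lambda=2^{O(w)}$. Divide it into epochs as in Sec.~\ref{sec:prelim}. For a version $V$, let $Y_V$ be the set of names of the nonempty prefixes of its strings. Every name is accompanied by a pointer to its record.

The job of $V$ first applies Lemma~\ref{lem:mod} to obtain a modulus $M_V\le(3wk)^6w^3\le k^7$ that separates $Y_V$. For an empty version, $M_V=1$. Let $Q_V\le k^{7\lambda}$ be the product of the moduli of $V$ and of its ancestors.

A \emph{class} is a pair $(V,r)$ with $r\in[Q_V]$. Its parent is $(V',r\bmod Q_{V'})$, where $V'$ is the parent of $V$. The classes of epoch $1$ are the children of a root. The classes that have been created form the \emph{residue trie}.

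For every $y\in Y_V$ in turn, the job of $V$ creates the class $(V,y\bmod Q_V)$ together with its missing ancestors. Such a step is not interrupted. We call $y$ the \emph{owner} of $(V,y\bmod Q_V)$. Since $M_V$ divides $Q_V$, a class has at most one owner.

Every class stores a \emph{list} of its own owner and the owners of its ancestors, in a static dictionary of $O(w)$ words. By Observation~\ref{obs:epoch}(2), all owned classes of $V$ are created before any other job creates a class of $V$ or of a descendant of $V$. Hence a list never changes. By Observation~\ref{obs:epoch}(3), an arrival creates $B\poly(w)$ classes and causes $B\poly(w)$ other work.

Let $V_i$ be the current version of epoch $i$. Write $Y_i\triangleq Y_{V_i}$ and $\nu_i(y)\triangleq(V_i,\,y\bmod Q_{V_i})$. The construction gives the following property.

\begin{observation}\label{obs:res}
Let $y\in Y_j$. If $i\le j$, then $\nu_i(y)$ exists. If $i\ge j$ and $\nu_i(y)$ exists, then its list contains $y$.
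\end{observation}

\subsection{The Bins}
A \emph{bin} is a residue trie whose classes are addressed directly by their residues. Every epoch has two arrays of $k^{7\lambda}$ entries, which its versions use alternately. The job of $(i,T)$ clears its array when it starts. At that time the previous user $(i,T-2m_i)$ is no longer current, and the jobs of its descendants have finished.

\begin{claim}\label{clm:bin}
A bin that stores a sequence $X$ of at most $k=B^\lambda$ strings occupies $k^{O(\lambda)}$ words and has insertion time $B\poly(w)$. Given some leading bits of $\ell_X(x)$, it finds the next $d$ bits in time $O(d+\log\lambda)$. Given $\ell_X(x)$, it finds the record of the corresponding node in time $O(1+\log\lambda)$.
\end{claim}
\begin{proof}
The space and the insertion time follow from the construction. The given bits specify an interval $[\alpha,\alpha+2^dg)$ that contains $\ell_X(x)$, and we need $z=\lfloor(\ell_X(x)-\alpha)/g\rfloor$.

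For $1\le r<2^d$ with $\alpha+rg\le|x|$, let $y_r$ be the name of the prefix of $x$ of length $\alpha+rg$. Let $z_j$ be the largest $r$ with $y_r\in Y_j$, or zero if there is none. Since $Y_j$ is closed under taking nonempty prefixes, $z_j\ge r$ holds exactly when $y_r\in Y_j$. Moreover, $z=\max_jz_j$.

To perform a test $(i,r)$, inspect $\nu_i(y_r)$ and apply Observation~\ref{obs:res}.
\begin{itemize}
\item If the class does not exist, then $z_j<r$ for all $j\ge i$.
\item If it exists and its list does not contain $y_r$, then $z_j<r$ for all $j\le i$.
\item If its list contains $y_r$, then $z\ge r$, and we obtain the record.
\end{itemize}
A test takes constant time, so Lemma~\ref{lem:max}(b) applies. For the last assertion, use the single row that corresponds to the length $\ell_X(x)$, unless this length is zero.
\end{proof}

\subsection{The Node Dictionary}\label{sec:dict}
We build $\Dict_p$ by turning names into short strings, which are stored in an instance of $\Search_p$.

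\head{Case 1: $9\lambda_p\kappa>w$.}
Cut each name into at most $27\lambda_p$ symbols of at most $\kappa$ bits. A prefix of the resulting string is named by a $1$ followed by its bits. An insertion into $\Dict_p$ inserts at most $3w$ such strings into $\Search_p$, and attaches to each a pointer to the original record. A lookup searches for its string and checks whether all of it is matched.

\head{Case 2: $9\lambda_p\kappa\le w$.}
Use a residue trie with $B=B_p$ and $\lambda=\lambda_p$, and store it as the trie of $\Search_p$. The name of a class $(V,r)$ with $V=(i,T)$ is the triple $(i,T,r)$, which fits in $9\lambda_p\kappa\le w$ bits. Its last symbol is the pair $(T,\lfloor r/(Q_V/M_V)\rfloor)$. This pair distinguishes the class from its siblings and has at most $K^9$ possible values.

A lookup of $y$ searches for the string whose prefixes are $\nu_1(y),\ldots,\nu_\lambda(y)$. The name and the last symbol of each prefix are computed in constant time from $y$ and the stored moduli. By Observation~\ref{obs:res}, $y$ is present if and only if it is in the list of the returned class.

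\medskip
In both cases, an insertion makes at most $B_p\poly(w)\le B_p^2/2$ insertions into $\Search_p$, and does at most $B_p^2$ other work. This gives the stated capacity and insertion time. A lookup consists of constant work and one search with $L\le27\lambda_p$.

A recursive step either lengthens names by one bit or shortens them to at most $w$ bits. The depth of the recursion is less than $w$, so names never exceed $3w$ bits.

\subsection{Functionality}
We now construct $\Search_p$. Let $C\ge1$ be an integer constant, fixed in Sec.~\ref{sec:time}, and let $q\triangleq p-C$.

\head{Levels.}
Let $X_p$ be the sequence of all inserted strings. Its trie is stored explicitly. For $0\le j<p$, let $X_j$ consist of the strings released by a sampler with period $B_j^4$ that observes $X_{j+1}$. Thus $\TT(X_0)\subseteq\cdots\subseteq\TT(X_p)$. The record of a node $v$ stores $\lev(v)$, the least $j$ with $v\in\TT(X_j)$. Level $j$ has the following components.
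\begin{itemize}
\item For every node $v$, a bin $\Bin(v,j)$ stores the first $B_{j-1}^5$ strings of $X_j$ that pass through $v$. Its parameters are $B=B_j$ and $\lambda=5\lambda_j/\lambda_{j-1}$. It is initialized when first used.
\item If $j\le q$, an instance of $\Dict_j$ stores $X_j$. Its capacity suffices because $|X_j|\le K/B_j^4$.
\end{itemize}

\begin{observation}\label{obs:complete}
If $\lev(v)=j$, then $\Bin(v,j)$ stores all strings of $X_j$ that pass through $v$.
\end{observation}
\begin{proof}
For $j=0$, the capacity is $K^5$. For $j>0$, we have $v\notin\TT(X_{j-1})$. By Observation~\ref{obs:sample}, the weight of $v$ in $X_j$ is at most $B_{j-1}^4w^3\le B_{j-1}^5$.
\end{proof}

\head{Insertions.}
A new string is inserted immediately into the trie and into at most $L+1$ bins of level $p$. When the sampler of a level $j<p$ selects a string, the components of level $j$ need $O(B_j^4)$ time to insert it. This is done in the background, in slices of constant time, during the next $B_j^4$ arrivals to $X_{j+1}$. When the string is released, we commit, update the values $\lev(v)$ along it, and pass it to the next sampler.

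One insertion causes at most one arrival in each level. Its total time is therefore $B_p\poly(w)\le B_p^2$.

\head{Searches.}
Fix a query $x$ and let $\ell_j\triangleq\ell_{X_j}(x)$. Then $\ell_0\le\cdots\le\ell_p$, and we seek the prefix of length $\ell_p$. Let $b$ be the least power of two with $L<2^b$, and regard each $\ell_j$ as a $b$-bit integer. Define the \emph{stride} of level $j$ by
\[
d_j\triangleq\begin{cases}\max\{1,\ b/2^{\lfloor(q-j)/2\rfloor}\}&\text{if }j\le q,\\ b&\text{if }j>q.\end{cases}
\]
The strides are nondecreasing powers of two that divide $b$.

The algorithm holds a prefix $v$ of $x$ in the trie, its level $j=\lev(v)$, a multiple $t<b$ of $d_j$, and the first $t$ bits of $\ell_j$. Initially $v$ is the root and $j=t=0$. It repeats the following steps.
\begin{enumerate}
\item Use $\Bin(v,j)$ to find the next $d_j$ bits of $\ell_j$. Let $t'\triangleq t+d_j$.
\item If $t'=b$, use the bin to obtain the record of the prefix of length $\ell_j$. If this node has no child along $x$ in $\TT(X_p)$, return it. Otherwise, \emph{jump} to that child.
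\item If $t'<b$, let $h$ be the least multiple of $2^{b-t'}$ that exceeds $\ell_j$. The known bits determine $h$. If $h\le|x|$, go through the levels $i>j$ for which $d_i$ divides $t'$, in increasing order, and look up the prefix of length $h$ in $\Dict_i$. At the first success, \emph{jump} to the node found. If no jump occurs, set $t\leftarrow t'$.
\end{enumerate}
A jump to $v'$ ends the iteration. It sets $v\leftarrow v'$ and $j\leftarrow\lev(v')$, rounds $t$ down to a multiple of the new stride, and keeps only the first $t$ known bits.

\begin{claim}\label{clm:inv}
Every jump increases $j$. At the start of every iteration, the bits held are the first $t$ bits of $\ell_j$, and
\begin{equation}\label{eq:inv}
\text{for every $i\ge j$, the integers $\ell_i$ and $\ell_j$ agree in their first $d_i\lfloor t/d_i\rfloor$ bits.}
\end{equation}
The algorithm returns the correct record.
\end{claim}
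\begin{proof}
The invariant is trivial when $t=0$. Since $v\in\TT(X_j)$ is a prefix of $x$, a longest match of $x$ in $X_j$ passes through $v$. Hence Step~1 is correct by Observation~\ref{obs:complete} and Claim~\ref{clm:bin}. A level $i$ used in Step~3 has $d_i<b$, so $i\le q$ and $\Dict_i$ exists.

Suppose Step~3 ends without a jump, and let $i\ge j$. If $d_i$ divides $t'$, then $\ell_j\le\ell_i<h$, so $\ell_i$ and $\ell_j$ agree in their first $t'$ bits. Otherwise, $\lfloor t'/d_i\rfloor=\lfloor t/d_i\rfloor$. In both cases, \eqref{eq:inv} is preserved.

The target of a jump is a prefix of $x$ longer than $\ell_j$, so its level $j'$ exceeds $j$. By \eqref{eq:inv} with $i=j'$, the bits that are kept are bits of $\ell_{j'}$. For $i\ge j'$, the rounding does not change $\lfloor t/d_i\rfloor$, and both $\ell_i$ and $\ell_{j'}$ agree with $\ell_j$ in the first $d_i\lfloor t/d_i\rfloor$ bits. Thus \eqref{eq:inv} holds for $j'$.

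Every iteration increases $(j,t)$ lexicographically, so the algorithm terminates. It returns a prefix of $x$ that has no child along $x$, which is the longest stored prefix.
\end{proof}

\subsection{Time and Space Analysis}\label{sec:time}
\begin{claim}\label{clm:time}
For a suitable constant $C$, a lookup in $\Dict_p$ takes $O(2^p)$ time, and a search in $\Search_p$ takes $O(\log L+2^p)$ time.
\end{claim}
\begin{proof}
Let $D_i$ bound the lookup time of $\Dict_i$. By the definition of the strides,
\begin{equation}\label{eq:sums}
\sum_{j=0}^pd_j\le(C+4)b+p+1,
\qquad
\sum_{0\le j\le q}\frac b{d_j}\,2^j\le\sum_{0\le j\le q}2^{(q+j)/2}\le4\cdot2^q.
\end{equation}

\emph{The bins.}
A jump to level $j'$ discards at most $d_{j'}$ bits, including those just computed, and each level is entered at most once. Hence Step~1 computes at most $b+\sum_jd_j$ bits in total. There are at most $b/d_j$ iterations in level $j$. By \eqref{eq:par} and Claim~\ref{clm:bin}, each costs $O(d_j+2^j)$, apart from its lookups. By \eqref{eq:sums}, the total is $O(Cb+2^p)$.

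\emph{The lookups.}
The algorithm uses $\Dict_i$ only while $j<i$, and only when $d_i$ divides $t'$. After such a lookup, there are two possibilities. The first is a jump to a level at least $i$. (A jump to a smaller level is impossible, because the lookups in levels $j+1,\ldots,i-1$ have failed.) In this case $\Dict_i$ is never used again. The second is that $t$ becomes $t'$. Later jumps to levels below $i$ cannot round $t$ below this value, since their strides divide it. Therefore $\Dict_i$ is used at most $b/d_i$ times.

It follows that a search takes time
\begin{equation}\label{eq:search}
O\Big(Cb+2^p+\sum_{0\le i\le q}2^{(q-i)/2}D_i\Big).
\end{equation}
The hidden constant does not depend on $C$ or $p$. It includes the overhead of reading components that are being updated in the background.

A lookup in $\Dict_p$ performs one search with $L\le27\lambda_p$, so $b=O(2^p)$. Thus, for an absolute constant $\gamma$,
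\[
D_p\le\gamma C2^p+\gamma\sum_{0\le i\le q}2^{(q-i)/2}D_i .
\]
Choose $C$ with $2^C\ge8\gamma$, and let $A\triangleq2\gamma C$. If $D_i\le A2^i$ for all $i<p$, then \eqref{eq:sums} gives
\[
D_p\le\gamma C2^p+4\gamma A2^{p-C}\le A2^p .
\]
The sum is empty for $p<C$, so this also covers the base case. Substituting into \eqref{eq:search} gives the search time.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:poly}]
Use $\Search_P$ with $L=w$. Its insertion time is at most $B_P^2=\sigma^2$, and its search time is $O(\log w)$ by Claim~\ref{clm:time}.

By Claim~\ref{clm:bin} and \eqref{eq:par}, the number of words in a bin of level $j$ is
\[
B_{j-1}^{\,O(\lambda_j/\lambda_{j-1})}=K^{O(\lambda_j/\lambda_{j-1}^2)}=K^{O(1)}.
\]
An instance has $O(wK)$ nodes, each with at most $P+1$ bins and an array of $K^9$ children. Hence the space $S_p$ of $\Search_p$ satisfies $S_p\le K^{O(1)}+O(\sum_{j<p}S_j)$, with absolute constants. This gives $S_P\le2^{O(P)}K^{O(1)}=K^{O(1)}$. In the same way, initialization takes time $2^{O(P)}\poly(w)\le\sigma^2$.
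\end{proof}

\section{Prefix Search (Near-Linear Space)}\label{sec:linear}
From here on, $\poly(w)$ may include powers of $\sigma$.

\begin{lemma}\label{lem:linear}
For every $N\le2^w$, there is a prefix search structure for $N$ keys with $N\poly(w)$ words, initialization and insertion time $\poly(w)$, and search time $O(\log w)$.
\end{lemma}

We store the binary trie of the keys explicitly. Every node has an array of its ancestors and a list of the keys below it, in order of arrival. A node of weight less than $\sigma$ also keeps these keys in a balanced search tree.

A \emph{scale} is an integer $e\ge0$ with $W_e\triangleq\sigma^{2^e}\le N$. There are $O(\log w)$ scales. Let $h\triangleq2c+1$, where $c$ is the constant of Lemma~\ref{lem:poly}.

\head{The Summaries.}
Scale $e$ has a sampler with period $W_e/\sigma$ that observes all inserted keys. By Observation~\ref{obs:sample}, every non-root node of weight at least $W_e/2$ lies on a released key.

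Divide the released keys into epochs, with $B=W_e$ and the least $\lambda$ for which $W_e^\lambda\ge N$. We run jobs only for the first $\min\{h,\lambda\}$ epochs. Each job builds a static dictionary of the prefixes of its keys. The \emph{summary} $H_e$ is the trie of the keys in these epochs. It only grows, and membership in it is tested with at most $h$ static lookups.

A selected key causes $W_e\poly(w)$ work. We do this work in the background during the next $W_e/\sigma$ insertions, and commit when the key is released. Thus a summary costs $\poly(w)$ time per insertion and $N\poly(w)$ words.

A released key is \emph{pending} if it lies in an epoch after the $h$th. If $\lambda\le h$, no key is pending. Otherwise, the pending keys are consecutive in the order of release, and by Observation~\ref{obs:epoch}(1) their number is less than
\[
\Pi_e\triangleq2W_e^{\lambda-h}\le2N/W_e^{2c}.
\]

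\head{The Active Nodes.}
A node is \emph{$e$-active} if it is not in $H_e$ and its weight lies in $[W_e/2,\,W_e^2)$.

\begin{claim}\label{clm:active}
With $\poly(w)$ time per insertion and $N\poly(w)$ words, one can maintain, for every $e$-active node $v$ of weight at least $W_e$, a structure from Lemma~\ref{lem:poly} that contains all keys below $v$.
\end{claim}
\begin{proof}
An $e$-active node lies on a released key. The first such key is pending, because the node is not in $H_e$. In particular, there are no active nodes unless $\lambda>h$, in which case $W_e^2\le N$ and Lemma~\ref{lem:poly} applies with $K=W_e^2$.

In that case, reserve $w\Pi_e$ blocks of $K^c=W_e^{2c}$ words each, for a total of at most $2Nw$ words. Every node records the index of the first released key through it. The block of an active node is determined by its depth and by this index modulo $\Pi_e$. Distinct pending keys have distinct residues, so nodes that are active simultaneously have distinct blocks.

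Weights and $H_e$ only grow. Hence a node is $e$-active during at most one interval of time, which starts when its weight reaches $W_e/2$. At that moment, initialize a structure in its block. Whenever another key is inserted below the node and the node is still active, insert the next two keys of its list into the structure, or one key if only one remains. The structure has caught up when the weight reaches $W_e$, and it stays complete afterwards. Its records store pointers to the corresponding records of the main trie.

An insertion first updates the trie and the summaries, and then serves at most $w$ active nodes of the scale. Inactive nodes never access their blocks.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:linear}]
The space and the insertion time follow by summing over the scales, and initialization takes $\poly(w)$ time. It remains to describe a search for $x$.

Let $z_e$ be the length of the longest prefix of $x$ in $H_e$. Whether $z_e\ge r$ is tested in constant time. By Lemma~\ref{lem:max}(a), we find in $O(\log w)$ time the record of the longest prefix of $x$ that belongs to any summary. If there are no scales, this prefix is the root. If it has no child along $x$, return it. Otherwise, let $v$ be that child. Note that $v$ belongs to no summary.

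If the weight of $v$ is less than $\sigma$, find the neighbors of $x$ in the balanced tree of $v$. One of them shares the longest prefix with $x$, and a binary search over its ancestors gives the record. Otherwise, the weight of $v$ lies in $[W_e,W_e^2)$ for some scale $e$. Then $v$ is $e$-active, and a search in the structure of Claim~\ref{clm:active} gives the answer. Both cases take $O(\log w)$ time.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:succinct}}\label{sec:proof}
Theorem~\ref{thm:main} follows from Lemmas~\ref{lem:reduce} and~\ref{lem:linear}.

For Theorem~\ref{thm:succinct}, let $r\triangleq\lfloor\log(u/n)\rfloor$ and $g\triangleq\lceil\log w\rceil$. Divide the sorted distinct keys into consecutive \emph{chunks}. Consider a key of multiplicity $\mu$ at distance $d$ from the previous key of its chunk, where $d=0$ for the first key. Its codeword consists of the low $r$ bits of $d$, followed by the Elias gamma codes of $\lfloor d/2^r\rfloor+1$ and of $\mu$. The length of the codeword is $O(w)$, and it is also at most $r+O(d/2^r+\mu)$. The total length is therefore at most $Z\triangleq n\log(u/n)+O(n)$.

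Keep the length of every chunk between $gw$ and $4gw$ bits, except that a sole chunk may be shorter. An update changes $O(1)$ codewords, and the bounds are restored by $O(1)$ merges and splits of adjacent chunks. Store the first key of every chunk, with a pointer to the chunk, in the dictionary of Theorem~\ref{thm:main}. Store the chunk itself as a linked list of pages of $\lceil\sqrt g\rceil$ words, taken from a common free list. The dictionary, the links, and the partly filled pages add $O(Z/\sqrt g+gw)=o(Z)$ bits.

An operation makes $O(1)$ calls to the dictionary and scans and rewrites $O(1)$ chunks. To scan a chunk, use a table that lists, for every string of $\lfloor\frac12\log n\rfloor$ bits, the boundaries of the complete codewords at its start and the partial sums of their distances. A codeword that does not fit in this window is decoded directly in constant time, with a similar table for finding the leading one. Any two consecutive steps advance by $\Omega(w)$ bits, so a scan takes $O(g)$ steps. The position within the last window is found by binary search in $O(\log w)$ time. The tables take $o(n)$ bits and $o(n)$ time to build. Every operation thus takes $O(\log\log n)$ time, and Theorem~\ref{thm:succinct} follows.

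\end{document}
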